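\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\def\e{\varepsilon}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\bM{{\bf M}}
\def\bF{{\bf F}}
\def\cV{\mathcal V}
\def\cS{\mathcal S}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Large deviations of vortices in the Villain model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Villain model on the discrete torus of side $N$ in dimension $n\ge3$, at a low temperature that does not depend on $N$. After discarding the microscopic vortices we regard the vorticity as an $(n-2)$-current, and prove that it satisfies a large deviation principle in the flat norm at speed $N^{n-2}\log N$. The rate function is finite only on integral boundaries, where it equals the mass multiplied by $\pi$ times the helicity modulus. In particular it is isotropic, and in dimension three a vortex conditioned to span a small macroscopic area is a round ring.
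\end{abstract}

\section{Introduction}
The Wulff theory of Dobrushin, Koteck\'y and Shlosman \cite{DKS}, extended to higher dimensions by Bodineau \cite{Bo} and by Cerf and Pisztora \cite{CP}, derives a geometric variational problem from a Gibbs measure. At a fixed low temperature the macroscopic interfaces of the Ising model satisfy a large deviation principle, whose rate function is an anisotropic perimeter. For spins with values in the circle, interfaces are replaced by vortices, which have codimension two. Their variational theory is well developed: at a logarithmic scaling, Ginzburg--Landau energies \cite{JS,ABO,CDO} and the energy of the $XY$ model \cite{AC} $\Gamma$-converge to a multiple of the mass of integral currents. These results concern the energy alone. The problem addressed here is to derive the same functional from a Gibbs measure at a fixed positive temperature.

We solve it for the Villain model on $\T_N=(\Z/N\Z)^n$, $n\ge3$. This is the probability measure with density proportional to
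\begin{equation}\label{villain}
\exp\Bigl(-\frac\beta2|d\theta+2\pi m|^2\Bigr),
\end{equation}
where $\theta$ assigns an angle to each site and $m$ an integer to each edge. The vorticity is $dm$. We remove its microscopic components and rescale the rest to a current $T_N$ on the unit torus. We show that for every fixed large $\beta$, in the sense of large deviations,
\begin{equation}\label{informal}
\PP(T_N\approx T)=\exp\bigl(-(\pi\Upsilon\,\bM(T)+o(1))\,N^{n-2}\log N\bigr).
\end{equation}
Here $\bM$ is the Euclidean mass and $\Upsilon=\Upsilon(\beta)<\beta$ is the helicity modulus of \cite{FBJ}. For $n=3$, a ring of radius $R$ lattice units thus has free energy $2\pi^2\Upsilon R\log R$ to leading order. This is the expression on which the Langer--Fisher theory of the decay of superflow is based \cite{LF}.

To our knowledge no large deviation principle for vortex lines at fixed temperature was available. Fr\"ohlich and Spencer \cite{FS} and Dario and Wu \cite{DW} describe the spin correlations of \eqref{villain} at fixed large $\beta$. Newman and Wu \cite{NW} for the $XY$ model, and Hairer and Seong \cite{HS} for planar Ginzburg--Landau vortices, let the temperature vanish together with the microscopic length. El Bouanani and Rouleux \cite{ER} study vortices of a planar mean-field free energy. We use the Gaussian form of \eqref{villain}, and make no claim for the cosine interaction or for all temperatures below the critical one.

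\smallskip
The main points can be seen for $n=3$. A vortex line of length $N$ creates a field of size $1/\mathrm{dist}$, with energy $\pi\beta N\log N$. This field polarizes the microscopic vortices, which have positive density, and their response turns $\beta$ into $\Upsilon$. The correction has the same order as the energy, but is far below the volume and surface terms of the free energy.

To compute it, we bound the probability of a long vortex by the characteristic function of a log-concave measure $\nu$, using a sine-Gordon representation as in \cite{FS,DW}. This function is needed at points where it is as small as $e^{-cN\log N}$, beyond the reach of a central limit theorem. A constant complex translation, as in \cite{MS}, gives this order but not the constant. We use a random translation, adapted to a Langevin dynamics for $\nu$. The dynamics, and the idea of complexifying it, are those of Conlon and Dabkowski \cite{CD}. Their Gaussian approximation requires the imaginary part of the source to be small in $\ell^p$ for some $p\le3$, which fails for the field of a macroscopic vortex. Ours holds for sources that are polynomially small in $\ell^\infty$.

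That restriction produces an effective energy which is quadratic near $0$ and grows linearly. By convexity it still controls the differences of the spins at a mesoscopic distance $R$, and hence the mean of the $XY$ energies on the translates of $R\Z^n$. Such means over translated lattices, and the use of Jacobians of local averages to measure the vorticity of $S^1$-valued functions, are techniques of Solci \cite{So} for nonlocal energies. We adapt them to reduce the geometry to the Ginzburg--Landau theorem.

\smallskip
Section \ref{prel} introduces the currents and the model, and states the results. Section \ref{comp} is deterministic, and treats the effective energies. Section \ref{dual} constructs $\nu$, identifies the helicity modulus and proves the Gaussian estimate. The upper and lower bounds are proved in Section \ref{ldp}.

\section{Preliminaries and statement of the main result}\label{prel}
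Throughout, $n\ge3$, $N$ is large, and
$$\Lambda_N=N^{n-2}\log N,\qquad \ell=(\log N)^2 .$$
The letters $C,c$ denote positive constants independent of $N$.

\subsection{Currents}
We refer to \cite{Fe} for currents. On $\T=\mathbb R^n/\Z^n$ we use the Hodge star to identify currents of codimension one and two with $1$-forms and $2$-forms with distributional coefficients. The boundary operator is then $d$, up to sign. Let $\mathcal B$ be the space of the forms $T=d\alpha$, with $\alpha$ a $1$-form of finite mass, endowed with the flat norm
$$\bF(T)=\inf\{\bM(\alpha): d\alpha=T\}.$$
An {\em integral boundary} is an element of $\mathcal B$ that is an integer-multiplicity rectifiable current of finite mass. The homology of $\T$ has no torsion, so these are the integral cycles homologous to zero. By the homotopy formula,
\begin{equation}\label{transl}
\bF(T(\cdot+\xi)-T)\le C|\xi|\,\bM(T)\qquad\hbox{for }T\in\mathcal B .
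\end{equation}

For $v\in H^1(\T;\mathbb C)$ we set
$$Jv=\frac12d\im(\bar v\,dv),\qquad G_\e(v)=\int_\T\frac12|\nabla v|^2+\frac1{4\e^2}(1-|v|^2)^2\,dy .$$
Since $2(Jv-Jw)=d\im\bigl(\overline{(v-w)}\,d(v+w)\bigr)$, we have
\begin{equation}\label{jac}
\bF(Jv-Jw)\le \|v-w\|_{L^2}\bigl(\|\nabla v\|_{L^2}+\|\nabla w\|_{L^2}\bigr).
\end{equation}
The next result is \cite[Theorem C]{CDO} for the trivial bundle, and is the version for closed manifolds of \cite{JS,ABO}.

\begin{theorem}[Ginzburg--Landau energies]\label{GL}
{\rm(i)} If $G_\e(v_\e)\le C|\log\e|$ along a sequence $\e\to0$, then along a subsequence $Jv_\e\to\pi T$ in $\mathcal B$, where $T$ is an integral boundary, and $\liminf G_\e(v_\e)/|\log\e|\ge\pi\bM(T)$.

{\rm(ii)} For every integral boundary $T$ there are $v_\e$ such that $Jv_\e\to\pi T$ in $\mathcal B$ and $\limsup G_\e(v_\e)/|\log\e|\le\pi\bM(T)$.
\end{theorem}

In \cite{CDO} the convergence holds in $W^{-1,p}$ for $1\le p<n/(n-1)$. This implies convergence in $\mathcal B$, because an exact form in $W^{-1,p}$, $p>1$, has a primitive with controlled $L^p$ norm.

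\subsection{The Villain model}
Let $D_jf(x)=f(x+e_j)-f(x)$. Discrete $1$-forms $A_j(x)$ live on the edges of $\T_N$, and $2$-forms on the plaquettes, with $(df)_j=D_jf$ and $(dA)_{jl}=D_jA_l-D_lA_j$. We write $\la\cdot,\cdot\ra$ for the standard bilinear pairing, $|\cdot|$ for the $\ell^2$ norm and $\|\cdot\|_p$ for the $\ell^p$ norm. Let $d^*$ be the adjoint of $d$, and let $P$ be the orthogonal projection onto the space $\cV$ of real $1$-forms with $d^*A=0$. Note that $\cV$ contains the constant forms.

Let $\PP$ be the law \eqref{villain} of $\theta\colon\T_N\to[0,2\pi)$ and the integer $1$-form $m$. The {\em helicity modulus} of $\T_N$ is
$$\Upsilon_N=\beta-\beta^2N^{-n}\,\EE\Bigl[\Bigl(2\pi\sum_xm_1(x)\Bigr)^2\Bigr].$$
It is the second derivative at $t=0$ of $-N^{-n}\log Z(t)$, where $Z(t)$ is the partition function with $t$ added to $d\theta+2\pi m$ on all edges of direction $e_1$.

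\subsection{A notion of macroscopic vorticity}
Two plaquettes are {\em adjacent} if they lie in a common three-dimensional cube. A {\em vortex} is a nonzero closed integer $2$-form $\omega$ with connected support. It is {\em short} if $\|\omega\|_1\le\ell$, and {\em long} otherwise. Every closed integer $2$-form is the sum of its restrictions to the connected components of its support. These are vortices, which we call its {\em components}.

To the site $x$ we associate the cube $(x+[0,1)^n)/N$ of $\T$. For a function $f$, we let $\iota_Nf$ be equal to $f(x)$ on this cube. For a form $\omega$ of degree $|I|\in\{1,2\}$, we let $\iota_N\omega$ be the sum of the measures $\omega_I(x)\,dy_I\,\mathcal H^{n-|I|}$, each carried by the face of the cube of $x$ on which $Ny_j=x_j+1$ for all $j\in I$. Then
$$d\,\iota_N=\iota_Nd,\qquad \bM(\iota_N\omega)=N^{|I|-n}\|\omega\|_1 .$$

\begin{definition}[Macroscopic vorticity]\label{defT}
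Let $Q$ be the sum of the long components of $dm$. We set $T_N=\iota_NQ$.
\end{definition}
Short vortices are exact (see Section \ref{rep}), so $T_N\in\mathcal B$.

\subsection{The main result}
\begin{theorem}[Large deviations]\label{main}
For every $n\ge3$ there are $\beta_0,c>0$ such that the following holds for all $\beta\ge\beta_0$.
\begin{enumerate}
\item[{\rm(i)}] {\rm(helicity modulus)} The limit $\Upsilon=\lim_N\Upsilon_N$ exists, and $0<\beta-\Upsilon\le e^{-c\beta}$.
\end{enumerate}
Set $I(T)=\pi\Upsilon\bM(T)$ if $T$ is an integral boundary, and $I(T)=+\infty$ otherwise.
\begin{enumerate}
\item[{\rm(ii)}] {\rm(upper bound)} For every closed set $\mathcal K\subset\mathcal B$,
$$\limsup_{N\to\infty}\frac1{\Lambda_N}\log\PP(T_N\in\mathcal K)\le-\inf_{\mathcal K}I .$$
\item[{\rm(iii)}] {\rm(lower bound)} For every open set $\mathcal O\subset\mathcal B$,
$$\liminf_{N\to\infty}\frac1{\Lambda_N}\log\PP(T_N\in\mathcal O)\ge-\inf_{\mathcal O}I .$$
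\end{enumerate}
\end{theorem}
The sublevel sets of $I$ are compact, since by Theorem \ref{GL} it is a multiple of the $\Gamma$-limit of an equi-coercive family. The counterpart of the Wulff shape is round, despite the lattice.

\begin{corollary}[Vortex rings]\label{ring}
Let $n=3$, $\beta\ge\beta_0$ and $0<r<1/(2\pi)$. Then
$$\lim_{N\to\infty}\frac1{N\log N}\log\PP\bigl(\bF(T_N)\ge\pi r^2\bigr)=-2\pi^2\Upsilon r .$$
Conditionally on this event, the flat distance from $T_N$ to the set of oriented round circles of radius $r$ tends to $0$ in probability.
\end{corollary}

\section{The compactness result}\label{comp}
For $\tau>0$ let $\psi_\tau(t)=t^2/2$ if $|t|\le\tau$, and $\psi_\tau(t)=\tau|t|-\tau^2/2$ otherwise. This function is convex, and $\psi_\tau(t)\ge\frac12|t|\min\{|t|,\tau\}$. The effective energy of an integer $1$-form $M$ is
$$E_\tau(M)=\min_{\theta\colon\T_N\to\mathbb R}\ \sum_e\psi_\tau\bigl((d\theta+2\pi M)_e\bigr).$$
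In this section $\tau=N^{-\gamma}$, with $\gamma\in(0,1)$ fixed.

\begin{lemma}[Block averages]\label{block}
Let $\eta=d\theta+2\pi M$ and $\cE=\sum_e\psi_\tau(\eta_e)$, and suppose that $\cE+\|dM\|_1\le C\Lambda_N$. Set $R=\lceil2/\tau\rceil$, $r=R/N$ and $\e=r\log N$. Let $u=\iota_N(e^{i\theta})$, and let $v(y)$ be the mean of $u$ on $y+[0,r]^n$. Then
$$G_\e(v)\le(1+o(1))N^{2-n}\cE,\qquad \|v-u\|_{L^2}^2\le Cr^2\log N,\qquad \bF\bigl(Jv-\pi\iota_N(dM)\bigr)\le Cr\log N .$$
\end{lemma}

\begin{proof}
Let $\lambda$ be the sum of $\eta$ along a straight path of at most $R$ edges. Both $|e^{i\lambda}-1|^2$ and $|\lambda-\sin\lambda|$ are at most $|\lambda|\min\{|\lambda|,2\}$. Since $R\tau\ge2$, Jensen's inequality gives
\begin{equation}\label{path}
\max\bigl\{|e^{i\lambda}-1|^2,|\lambda-\sin\lambda|\bigr\}\le2R^2\psi_\tau(\lambda/R)\le2R\sum_{e\in\rm path}\psi_\tau(\eta_e).
\end{equation}
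We sum over the translates of the path, and obtain
\begin{equation}\label{diff}
\sum_j\|u(\cdot+re_j)-u\|^2_{L^2}\le2r^2N^{2-n}\cE,\qquad \sup_{\xi\in[-r,r]^n}\|u(\cdot+\xi)-u\|^2_{L^2}\le Cr^2N^{2-n}\cE .
\end{equation}
For the second bound we move one coordinate at a time. It implies the estimate of $v-u$.

The derivative $\partial_jv(y)$ is the mean of $r^{-1}(u(z+re_j)-u(z))$ over the face $\{z_j=y_j\}$ of $y+[0,r]^n$. Hence $\frac12\|\nabla v\|^2_{L^2}\le N^{2-n}\cE$. Moreover $2(1-|v(y)|^2)$ is the mean of $|u(z)-u(z')|^2$ over pairs of points of that cube. So the potential term of $G_\e(v)$ is at most $C(\log N)^{-2}N^{2-n}\cE$.

Let $\lambda_j(z)$ be the sum of $\eta$ along the $R$ edges of direction $e_j$ issuing from the site whose cube contains $z$. Then $u(z+re_j)=u(z)e^{i\lambda_j(z)}$. Let $\tilde\eta_j(y)$ be the mean of $r^{-1}\lambda_j(z)$ over the same face as before. The difference $|\im(\bar v\,\partial_jv)(y)-\tilde\eta_j(y)|$ is bounded by the mean over that face of
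$$r^{-1}\bigl(|\lambda_j(z)-\sin\lambda_j(z)|+|v(y)-u(z)|\,|e^{i\lambda_j(z)}-1|\bigr).$$
By \eqref{path} and \eqref{diff} its integral in $y$ is at most $Cr\log N$. Thus $\bF(2Jv-d\tilde\eta)\le Cr\log N$.

Finally, $\tilde\eta(y)$ is the mean of the measure $\iota_N\eta$ on $y+[0,r]^n$. So $d\tilde\eta$ is the corresponding average of translates of $2\pi\iota_N(dM)$, and we conclude by \eqref{transl}.
\end{proof}

Since $|\log\e|=(1-\gamma+o(1))\log N$, Theorem \ref{GL}(i) gives the following.

\begin{proposition}[Compactness]\label{liminf}
If $E_\tau(M_N)+\|dM_N\|_1\le C\Lambda_N$ along a sequence $N\to\infty$, then along a subsequence $\iota_N(dM_N)$ converges to an integral boundary $T$, and
$$\liminf E_\tau(M_N)/\Lambda_N\ge(1-\gamma)\pi\bM(T).$$
\end{proposition}

We also need optimal sequences whose energy lies on edges where the field is small.

\begin{proposition}[Recovery sequences]\label{recovery}
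For every integral boundary $T$ there are forms $\eta=d\theta+2\pi M$, depending on $N$ and with $M$ integer, such that
$$\iota_N(dM)\to T,\qquad \tfrac12|\eta|^2\le(\pi\bM(T)+o(1))\Lambda_N,\qquad |dM|^2=o(\Lambda_N),$$
and such that for every $\gamma\in(0,1)$, with $C$ independent of $\gamma$,
\begin{equation}\label{tail}
\sum_{|\eta_e|>N^{-\gamma/2}}\eta_e^2\le(C\gamma+o(1))\Lambda_N .
\end{equation}
\end{proposition}

\begin{proof}
Let $w$ be given by Theorem \ref{GL}(ii) for $\e=(N\log N)^{-1}$. By mollification we may take it smooth. For $z\in[0,1)^n$ we sample it on a translated lattice, setting $w^z(x)=w((x+z)/N)$. The mean in $z$ of
$$\frac{|dw^z|^2}{2\Lambda_N}+N^{2-n}\sum_x(1-|w^z(x)|)^2+N\|\iota_Nw^z-w\|_{L^2}^2$$
is at most $\pi\bM(T)+o(1)$. Indeed, the first term is controlled by Jensen's inequality on segments. The other two have vanishing mean, by the bound on the potential and by Poincar\'e's inequality.

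Fix $z$ for which this quantity does not exceed its mean. Write $w^z=|w^z|e^{i\theta}$ and $\sigma=e^{i\theta}$, and choose $M$ so that $|\eta_e|\le\pi$ for all $e$. Since $|\sigma-w^z|^2\le CN^{n-2}$, we get
\begin{equation}\label{xy}
\tfrac12|d\sigma|^2\le(\pi\bM(T)+o(1))\Lambda_N,\qquad\|\iota_N\sigma-w\|^2_{L^2}\le C/N .
\end{equation}
We have $|\eta_e|\le\frac\pi2|(d\sigma)_e|$. Also $\|dM\|_\infty\le2$, and each plaquette where $dM\ne0$ has an edge with $|\eta_e|\ge\pi/2$. So Lemma \ref{block} applies, and its function $v$ is polynomially close to $w$ in $L^2$. By \eqref{jac}, $\bF(Jv-Jw)\to0$, and hence $\iota_N(dM)\to T$.

Proposition \ref{liminf} now gives $\sum_e\psi_\tau(\eta_e)\ge((1-\gamma)\pi\bM(T)-o(1))\Lambda_N$. The edges with $|\eta_e|>\sqrt\tau$ contribute at most $\sqrt\tau|\eta|^2=o(\Lambda_N)$ to this sum. On the other edges,
$$\psi_\tau(\eta_e)\le\tfrac12\eta_e^2\le\tfrac12(1+o(1))|(d\sigma)_e|^2.$$
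So these other edges carry all of the energy in \eqref{xy} except for at most $(\gamma\pi\bM(T)+o(1))\Lambda_N$, which proves \eqref{tail}. The form $\eta$ does not depend on $\gamma$. Letting $\gamma\to0$ gives the bounds on $|\eta|^2$ and $|dM|^2$.
\end{proof}

\section{The dual measure}\label{dual}
\subsection{Sine-Gordon representation}\label{rep}
We set
$$b=4\pi^2\beta,\qquad a=\frac b{8n},\qquad K=P-\frac1{8n}d^*d,\qquad\tau_0=\ell^{-2}.$$
Since $0\le d^*d\le4nP$ on $1$-forms, we have $\frac12P\le K\le P$. Consider integer $1$-forms modulo differentials of integer functions. Integrating \eqref{villain} in $\theta$ and summing over a class shows that the class of $m$ has probability $Z^{-1}e^{-\frac b2|Pm|^2}$, with $Z$ a normalization. Moreover
\begin{equation}\label{split}
b|Pm|^2=a|dm|^2+b\la m,Km\ra .
\end{equation}

A short vortex $\omega$ lifts to $\Z^n$, where it is an $(n-2)$-cycle of the dual lattice contained in a cube of side $C\|\omega\|_1$. Pushing it to a corner, one coordinate at a time, gives an integer form $m_\omega$ supported in that cube, with
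$$dm_\omega=\omega,\qquad\|m_\omega\|_1\le C\|\omega\|_1^2 .$$
We choose these primitives once and for all in $\Z^n$, covariantly under translations and with $m_{-\omega}=-m_\omega$. The class of $m_\omega$ does not depend on the choice.

Let $\cS$ be the set of closed integer $2$-forms whose components are all short. For $s\in\cS$ let $m_s$ be the sum of the primitives of its components. Then $m=M+m_s$, where $s$ is the short part of $dm$ and $dM=Q$. We regard $M$ as a random class, and write $\PP(M)$ for its law.

\begin{lemma}[Cluster expansion]\label{cluster}
For large $\beta$, on the strip $\{\|\im X\|_\infty<2\tau_0\}$ of complex $1$-forms,
$$\sum_{s\in\cS}e^{-\frac a2|s|^2+i\sqrt b\la X,m_s\ra}=e^{U(X)} .$$
Here $U$ is holomorphic, even, translation invariant and real on real forms. With suprema taken over the strip,
\begin{equation}\label{dU}
\max_{\epsilon_1}\sum_{\epsilon_2,\dots,\epsilon_j}\sup|\partial_{\epsilon_1}\cdots\partial_{\epsilon_j}U|\le\delta:=e^{-c\beta}\le\tfrac14\qquad(j=1,2,3),
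\end{equation}
where the $\epsilon_l$ range over the edges and $c=c(n)$. Furthermore, for each $j_0$, $U$ is the sum of two terms: a finite-range interaction that does not depend on $N$ for large $N$, and a remainder satisfying \eqref{dU} with $e^{-j_0}$ in place of $\delta$.
\end{lemma}

\begin{proof}
Here constants depend only on $n$. The sum is the partition function of a gas of short vortices, two of which are incompatible if their supports meet or are adjacent. We use the Koteck\'y--Preiss theorem \cite{KP}, in the form of \cite{Ue}. It assumes that the activities $w$ satisfy
$$\sum_{\omega'\text{ incompatible with }\omega}|w(\omega')|e^{\|\omega'\|_1}\le\|\omega\|_1\qquad\hbox{for all }\omega .$$
It concludes that the logarithm of the partition function is an absolutely convergent sum over clusters, that is, finite multisets with connected incompatibility graph. The clusters incompatible with $\omega$ contribute at most $\|\omega\|_1$ in absolute value.

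At most $C^j$ vortices with $\|\omega\|_1=j$ contain a given plaquette, and $|\omega|^2\ge\|\omega\|_1$. So for large $a$ the assumption holds with $w(\omega)=e^{-\frac a2|\omega|^2+\frac a4\|\omega\|_1}$. In the strip we have $\sqrt b\,|\la\im X,m_\omega\ra|\le\|\omega\|_1$ for large $N$. Hence
$$U(X)=\sum_\cC\varrho(\cC)e^{i\sqrt b\la X,m_\cC\ra},\qquad\sum_{\cC\text{ containing a given plaquette}}|\varrho(\cC)|e^{\frac a4\|\cC\|}\le C .$$
Here $m_\cC$ and $\|\cC\|$ are the sums of $m_\omega$ and $\|\omega\|_1$ over the cluster, and $\varrho(\cC)=\varrho(-\cC)$ is real. The form $m_\cC$ is supported within distance $C\|\cC\|$ of the cluster, and $\|m_\cC\|_1\le C\|\cC\|^2$. So the clusters with $\|\cC\|=l$ contribute at most $Cl^{n+6}b^{3/2}e^{l-al/4}$ to \eqref{dU}. We sum over $l\ge1$, or over $l>j_0$ for the remainder.
\end{proof}

Write $H=\nabla^2U$. By Schur's test, in the strip and for all $p\in[1,\infty]$,
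\begin{equation}\label{schur}
\|H(X)\|_{p\to p}\le\delta,\qquad|(H(X)-H(X'))f|\le\delta\,|X-X'|\,\|f\|_\infty .
\end{equation}

Let $\nu$ be the probability measure on $\cV$ with density proportional to $e^{U(X)-\frac12\la X,K^{-1}X\ra}$. Let $\Gamma$ be its covariance, and $\hat\nu(F)=E_\nu e^{i\la F,X\ra}$. Let $\mu$ be the law on $\cS$ given by $\mu(s)=Z_\cS^{-1}e^{-\frac b2|Pm_s|^2}$, and set $\varphi=\sqrt b\,Pm_s$. Note that $\varphi$ is symmetric, and that $Z_\cS/Z=\PP(M=0)$. Gaussian integration gives, for real $F$,
\begin{equation}\label{SG0}
\sum_{s\in\cS}e^{-\frac a2|s|^2-\frac12\la F+\varphi,K(F+\varphi)\ra}=Z_\cS\,\hat\nu(F).
\end{equation}
By \eqref{split} this implies
\begin{equation}\label{SG}
E_\mu e^{\la KF,\varphi\ra}=e^{\frac12\la F,KF\ra}\hat\nu(F),\qquad\Gamma=K-K\,{\rm Cov}_\mu(\varphi)\,K .
\end{equation}
In particular $\hat\nu>0$ and $0\le\Gamma\le K$.

The probability $\PP(M)$ is a sum over the $s\in\cS$ compatible with $dM$, and for these $|dM+s|^2=|dM|^2+|s|^2$. We use \eqref{split}, drop the compatibility condition and apply \eqref{SG0}. This gives
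\begin{equation}\label{peierls}
\PP(M)\le e^{-\frac a2|dM|^2}\,\hat\nu(\sqrt b\,M).
\end{equation}

We shall use the dual description of $E_\tau$. If $\eta^*=d\theta+2\pi M$ is optimal and $A^*=\psi_\tau'(\eta^*)$, then $A^*\in\cV$, $\|A^*\|_\infty\le\tau$, and
\begin{equation}\label{duality}
E_\tau(M)=2\pi\la M,A^*\ra-\tfrac12|A^*|^2=\tfrac12|A^*|^2+\tau\|\eta^*-A^*\|_1 .
\end{equation}

\begin{lemma}[A priori bounds]\label{apriori}
For large $\beta$,
$$\EE\exp\Bigl(\frac a4|dM|^2+\frac12E_{\tau_0}(M)\Bigr)\le C,\qquad\PP(M\ne0)\le Ce^{-\ell/2}.$$
\end{lemma}

\begin{proof}
Let $A\in\cV$ with $\|A\|_\infty\le\tau_0$. We translate the contour in $\hat\nu$ by $iA$. Since $\re U(X+iA)\le U(X)+\delta|A|^2$, we get $\hat\nu(F)\le\exp(-\la F,A\ra+2|A|^2)$. Take $F=\sqrt bM$, and $A=A^*$ for $\tau=\tau_0$. If $\beta\ge16$, then \eqref{peierls} and \eqref{duality} give
$$\PP(M)\le\exp\Bigl(-\frac a2|dM|^2-E_{\tau_0}(M)\Bigr).$$

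Summing over the forms $Q$ whose components are all long, we have
\begin{equation}\label{entropy}
\sum_Qe^{-\frac a4|Q|^2}\le\exp\Bigl(\sum_{\omega\text{ long}}e^{-\frac a4\|\omega\|_1}\Bigr)\le\exp(CN^ne^{-\ell})\le1+e^{-\ell/2}.
\end{equation}
The classes with $dM=Q$ differ by elements of $H^1(\T_N;\Z)=\Z^n$. They are labelled by the vector $y=N^{1-n}\sum_xM(x)$, which ranges in a translate of $\Z^n$, and in $\Z^n$ itself if $Q=0$. By Jensen's inequality,
\begin{equation}\label{wind}
E_{\tau_0}(M)\ge N^n\sum_j\psi_{\tau_0}(2\pi y_j/N)\ge N^{n-2}\sum_j|y_j|\min\{|y_j|,1\}.
\end{equation}
Both claims follow by summing first in $y$ and then in $Q$.
\end{proof}

\subsection{Homogenization}
Let $W$ be a family of independent two-sided Brownian motions indexed by the edges. The measure $\nu$ is reversible for
\begin{equation}\label{sde}
dX_t=\bigl(-X_t+K\nabla U(X_t)\bigr)dt+\sqrt{2K}\,dW_t .
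\end{equation}
Set $H_t=H(X_t)$. The derivative of the flow is the propagator $\Phi_{t',t}$ of the linear equation $\dot f=(-1+KH_t)f$. By \eqref{schur}, $\|\Phi_{t',t}\|_{2\to2}\le e^{-(t-t')/2}$.

Let $(\mathsf Rf)_t=\int_0^\infty e^{-t'}f_{t-t'}\,dt'$. The stationary solution of \eqref{sde} is the fixed point of the contraction
\begin{equation}\label{picard}
X\mapsto\sqrt{2K}\,O+\mathsf RK\nabla U(X),\qquad O_t=\int_{-\infty}^te^{-(t-t')}dW_{t'} .
\end{equation}

The operators $P,K,\Gamma$ commute with translations. We denote their matrix symbols by $\hat P(k)$, $\hat K(k)$ and $\hat\Gamma_N(k)$, for $k\in\frac{2\pi}N\Z^n\cap(-\pi,\pi]^n$. The first two are restrictions of bounded periodic functions that are independent of $N$ and continuous for $k\ne0$. They equal the identity at $k=0$. The next lemma is a homogenization result of Naddaf--Spencer type \cite{NS}, and we prove it by an expansion like that of \cite{Bou}.

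\begin{lemma}[Long wavelengths]\label{homog}
There is $\kappa$, with $|\kappa-1|\le2\delta$, such that $\hat\Gamma_N(k_N)-\kappa\hat P(k_N)\to0$ whenever $N\to\infty$ and $k_N\to0$.
\end{lemma}

\begin{proof}
(a) {\em A formula for the symbol.} The Dirichlet form of \eqref{sde} is $E_\nu\la\nabla f,K\nabla g\ra$. Hence $\Gamma=\int_0^\infty E[\Phi_{0,t}]K\,dt$. By stationarity $\Gamma F=Ey_0$, where $y_t=\int_{-\infty}^t\Phi_{t',t}KF\,dt'$ solves $y=\mathsf RK(F+Hy)$.

By a {\em field} we mean a $\mathbb C^n$-valued function $f_t(x)$ of the noise which is covariant under translations in space and time. Its norm is given by $\|f\|^2=E|f_0(0)|^2=N^{-n}E|f_0|^2$. The conjugated operators $K^k=e^{-ik\cdot x}Ke^{ik\cdot x}$ and $H^k=e^{-ik\cdot x}He^{ik\cdot x}$ act on fields, with norms at most $1$ and $\delta$. So do $\mathsf R$ and $\Pi f=f-Ef$, with norm at most $1$.

Take $F=e^{ik\cdot x}F_0$, with $F_0$ constant, and write $y=e^{ik\cdot x}f$. Then $f$ is a field, $Ef=\hat\Gamma_N(k)F_0$, and
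$$f=Ef+\mathsf RK^k\Pi H^kf,\qquad Ef=\hat K(k)\bigl(F_0+EH^kf\bigr).$$
Therefore
\begin{equation}\label{dyson}
\hat\Gamma_N(k)=\bigl(1-\hat K(k)\Sigma_N(k)\bigr)^{-1}\hat K(k),\qquad\Sigma_N(k)=\sum_{j\ge0}E\,H^k(\mathsf RK^k\Pi H^k)^j ,
\end{equation}
where each term acts on constant vectors. The $j$-th term has norm at most $\delta^{j+1}$.

\smallskip
(b) {\em Convergence of each term.} We realize the noise of $\T_N$ as the restriction of a noise on $\Z^n$ to a centred cube. A sequence of fields, one for each $N$, is said to {\em converge} if the values $f_0(0)$ converge in $L^2$. The limit can be approximated by local variables, that is, functions of finitely many $W_e$. Since translations are isometries, every $f_t(x)$ then converges too. So convergence is preserved by $\mathsf R$, by $\Pi$, and by convolution with a fixed finitely supported kernel.

It is also preserved by $K^{k_N}\Pi$, with a limit that does not depend on the sequence $k_N\to0$. By density it suffices to check this for a field generated by a fixed centred local variable. Its spectral density is bounded by a constant $c_f$ independent of $N$. If $V$ is a finitely supported convolution, then
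$$\|K^{k_N}f-Vf\|^2\le c_fN^{-n}\sum_{k}|\hat K(k_N+k)-\hat V(k)|^2\longrightarrow\frac{c_f}{(2\pi)^n}\int|\hat K-\hat V|^2\,dk .$$
The last integral can be made arbitrarily small, which proves the claim. The same argument applies to $\sqrt K\,\Pi$. Both $K$ and $\sqrt K$ fix constant fields, so they preserve convergence.

By the last part of Lemma \ref{cluster}, $\nabla U(X)$ converges when $X$ does. Hence the iterates of \eqref{picard} converge. The contraction constant is at most $\delta$ for all $N$, so the stationary solution converges. The same part of Lemma \ref{cluster}, together with bounded convergence, shows that $H^{k_N}$ preserves convergence, with a limit independent of $(k_N)$. We conclude that $\Sigma_N(k_N)$ tends to a matrix $\Sigma$ that is independent of $(k_N)$.

\smallskip
(c) {\em Isotropy.} By \eqref{SG},
\begin{equation}\label{zero}
\hat\Gamma_N(0)=1-bN^{-n}\,{\rm Cov}_\mu\Bigl(\sum_xm_s(x)\Bigr).
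\end{equation}
The class of $m_s$ is canonical, so this matrix is invariant under permutations and reflections of the axes. It is therefore scalar. By \eqref{dyson} with $k_N=0$, $\Sigma$ is a real scalar, and $|\Sigma|\le\delta/(1-\delta)$. Since $\hat K(k_N)-\hat P(k_N)\to0$ and $\hat P$ is a projection, the lemma holds with $\kappa=(1-\Sigma)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}(i)} (helicity modulus)]
We have $\|m_s\|_1\le C\ell^2N^n$. By Lemma \ref{apriori} and \eqref{wind}, the fourth moment of $\sum_xm_1(x)$ is bounded by a power of $N$. Since $\PP(M\ne0)$ decays faster than every power, \eqref{zero} gives $\Upsilon_N=\beta\hat\Gamma_N(0)+o(1)$. Hence the limit exists, and
$$\Upsilon=\beta\kappa\ge\beta-2\beta\delta .$$
Given $\theta$, the $m_e$ are independent, with variances bounded below by a positive constant depending on $\beta$. So $\Upsilon<\beta$.
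\end{proof}

\subsection{A Gaussian estimate for complex sources}
\begin{lemma}[Gaussian estimate]\label{gauss}
Fix $\gamma,L>0$. Let $A,F_1,F_2$ be real $1$-forms such that
$$\|A\|_\infty\le LN^{-\gamma},\qquad|A|^2+|F_1|^2\le L\Lambda_N,\qquad\|F_2\|_1\le L\ell^2\Lambda_N .$$
Then, uniformly in these forms and in $z\in\mathbb C$ with $|z|\le2$,
$$\log\bigl|E_\nu e^{\la zA+iF_1+iF_2,X\ra}\bigr|\le\frac{\re(z^2)}2\la A,\Gamma A\ra-\im z\,\la F_1,\Gamma A\ra+o(\Lambda_N).$$
\end{lemma}

\begin{proof}
Fix a time $h>0$, and $p\ge2$ such that $n/p\le\gamma/2$. We denote by $\sigma_N$ any deterministic quantity of the form $N^{-\gamma/2+o(1)}$. In particular $\|A\|_p\le\sigma_N$.

\smallskip
(a) {\em Two bounds for the dynamics.} With $\Delta=d^*d$ acting on functions, $1-P=\int_0^\infty d\,e^{-t\Delta}d^*\,dt$. The gradient estimate for the heat kernel bounds the integrand by $C\min\{1,1/t\}$ as an operator on $\ell^\infty$. For $t\ge N^3$ the spectral gap bounds it by $CN^{n/2}e^{-ct/N^2}$. Thus $\|K\|_{\infty\to\infty}\le C\log N$. By interpolation, $\|K\|_{p\to p}\le C(\log N)^{1-2/p}=o(\log N)$. Gronwall's lemma then gives
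\begin{equation}\label{lp}
\|\Phi_{t',t}\|_{p\to p}+\|\Phi^{\mathsf T}_{t',t}\|_{p\to p}\le N^{o(1)}\qquad(0\le t'\le t\le h),
\end{equation}
along any real path $X$.

Next, adding a Cameron--Martin path $w$ to the noise changes the stationary solution at any time $t$ by at most
$$\sqrt2\int_{-\infty}^te^{-(t-t')/2}|\dot w_{t'}|\,dt'\le\sqrt2\,\|\dot w\|_{L^2}.$$
Let $\Psi$ be a function of $(X_t)_{0\le t\le h}$ that is $\lambda$-Lipschitz for the norm $\sup_t|X_t|$. Gaussian concentration \cite{Le} gives, with an absolute constant,
\begin{equation}\label{conc}
{\rm Var}\,\Psi\le C\lambda^2,\qquad\log Ee^{\Psi}\le E\Psi+C\lambda^2 .
\end{equation}

\smallskip
(b) {\em The complex translation.} Let $(\mathcal F_t)$ be the filtration of the noise, and set
$$g(t,x)=E[\la A,X_h\ra\mid X_t=x],\qquad u_t=\nabla g(t,X_t)=E[\Phi_{t,h}^{\mathsf T}A\mid\mathcal F_t].$$
Then $|\nabla g(t,\cdot)|\le e^{-(h-t)/2}|A|$ and $\|\nabla g(t,\cdot)\|_p\le\sigma_N$. By It\^o's formula,
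$$\la A,X_h\ra=g(0,X_0)+\mathcal N,\qquad\mathcal N=\int_0^h\la u_t,\sqrt{2K}\,dW_t\ra .$$
For $|z|<3$ let $\zeta$ solve the random differential equation
$$\dot\zeta=-\zeta+K\bigl(\nabla U(X+\zeta)-\nabla U(X)\bigr)+2zKu,\qquad\zeta_0=0 .$$
As long as $X+\zeta$ stays in the strip, \eqref{schur} and Gronwall's lemma give
$$\|\zeta_t\|_\infty\le\|\zeta_t\|_p\le\sigma_N,\qquad|\zeta_t|\le C|A| .$$
Since $\sigma_N<\tau_0$, the solution exists on $[0,h]$ and is holomorphic in $z$. By \eqref{schur} the nonlinear remainder in the equation has $\ell^2$ norm at most $\|\zeta\|_\infty|\zeta|$. Hence
\begin{equation}\label{lin}
|\zeta_h-zY|\le\sigma_N|A|,\qquad\hbox{where }Y=2\int_0^h\Phi_{t,h}Ku_t\,dt .
\end{equation}

For real $z$ the process $X+\zeta$ solves \eqref{sde} with noise $W_t+z\sqrt{2K}\int_0^tu$. By Girsanov's theorem, for every complex form $G$,
\begin{equation}\label{girsanov}
E_\nu e^{\la G,X\ra}=E\exp\Bigl(\la G,X_h+\zeta_h\ra-z\mathcal N-z^2\int_0^h\la u_t,Ku_t\ra dt\Bigr).
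\end{equation}
The variables $X_h$ and $\mathcal N$ have Gaussian tails, while $\zeta$ and $u$ are bounded. So for fixed $G$ the right-hand side is holomorphic in $z$, and \eqref{girsanov} holds for all $|z|<3$.

We now take $G=zA+iF_1+iF_2$. By \eqref{lin} and $\|F_2\|_1\|\zeta_h\|_\infty=o(\Lambda_N)$, the real part of the exponent is $\Psi+o(\Lambda_N)$, with a deterministic bound on the error. Here
$$\Psi=\re z\;g(0,X_0)+\re(z^2)\Bigl(\la A,Y\ra-\int_0^h\la u_t,Ku_t\ra dt\Bigr)-\im z\,\la F_1,Y\ra .$$
It remains to bound $Ee^\Psi$.

\smallskip
(c) {\em The mean of $\Psi$.} For a real form $F$, define $g^F$, $u^F$ and $\mathcal N^F$ as above with $F$ in place of $A$. Conditioning on $\mathcal F_t$ and using It\^o's isometry,
$$E\la F,Y\ra=2E\int_0^h\la u^F_t,Ku_t\ra dt=E[\mathcal N^F\mathcal N]=\la F,\Gamma A\ra-E[g^F(0,X_0)g(0,X_0)].$$
The variables $g(0,X_0)$ and $g^F(0,X_0)$ are centred, because $\nu$ is even. By \eqref{conc} the last term is at most $Ce^{-h}|F||A|$ in absolute value. Taking $F=A$ and $F=F_1$, we find
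$$E\Psi\le\frac{\re(z^2)}2\la A,\Gamma A\ra-\im z\,\la F_1,\Gamma A\ra+Ce^{-h}L\Lambda_N .$$

\smallskip
(d) {\em The fluctuations of $\Psi$.} Let $X,X'$ be two real paths, with propagators $\Phi,\Phi'$. Duhamel's formula, \eqref{schur} and \eqref{lp} give
$$|(\Phi_{t,h}-\Phi'_{t,h})f|+|(\Phi_{t,h}-\Phi'_{t,h})^{\mathsf T}f|\le N^{o(1)}\|f\|_p\sup_{t'}|X_{t'}-X'_{t'}| .$$
Solutions of \eqref{sde} with the same noise do not move apart. Taking $f=A$, we deduce that $x\mapsto\nabla g(t,x)$ is $\sigma_N$-Lipschitz in $\ell^2$. Taking $f=Ku_t$, we deduce that $Y$ is a $\sigma_N$-Lipschitz function of the path. Hence $\Psi$ has Lipschitz constant at most
$$2e^{-h/2}|A|+\sigma_N(|A|+|F_1|).$$
By \eqref{conc}, $\log Ee^\Psi\le E\Psi+(Ce^{-h}L+o(1))\Lambda_N$, with $C$ independent of $h$. We let $N\to\infty$ and then $h\to\infty$.
\end{proof}

\section{Proof of the large deviation result}\label{ldp}
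For the upper bound we translate along the optimal field in \eqref{duality}. For the lower bound we add a recovery sequence to the short vortices, and reverse Lemma \ref{gauss} by subharmonicity.

\begin{proof}[Proof of Theorem {\rm\ref{main}(ii)} (upper bound)]
Fix $L>0$ and $\gamma\in(0,1)$, and let $\tau=N^{-\gamma}$. We call a class $M$ {\em admissible} if the components of $dM$ are long and $|dM|^2+E_{\tau_0}(M)\le L\Lambda_N$. By Lemma \ref{apriori}, the random class fails to be admissible with probability at most $Ce^{-L\Lambda_N/2}$.

\smallskip
(a) {\em A single class.} We claim that, uniformly over admissible classes,
\begin{equation}\label{single}
\log\hat\nu(\sqrt b\,M)\le-\Upsilon E_\tau(M)+o(\Lambda_N).
\end{equation}
By \eqref{duality}, the optimal form for $E_{\tau_0}(M)$ can be written as $A^0+B^0$, with
$$|A^0|^2\le2L\Lambda_N,\qquad\|B^0\|_1\le L\ell^2\Lambda_N.$$
Let $A^*$ be the field in \eqref{duality} for $E_\tau(M)$. Since $E_\tau\le E_{\tau_0}$, we have $|A^*|^2\le2L\Lambda_N$. Let $\tilde A$ be the average of the translates of $A^*$ by the vectors of a lattice cube of side $\lfloor\log N\rfloor$ containing $0$. Then $\tilde A\in\cV$, $\|\tilde A\|_\infty\le\tau$ and $|\tilde A|\le|A^*|$. The symbol of this average is at most $C/(|k|\log N)$, so Lemma \ref{homog} gives
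$$|\Gamma\tilde A-\kappa\tilde A|=o(1)|A^*| .$$

Since $\nu$ is carried by $\cV$, we have $\hat\nu(\sqrt bM)=\hat\nu(\sqrt\beta(A^0+B^0))$. We apply Lemma \ref{gauss} with
$$z=i,\qquad A=\sqrt\beta\,\tilde A,\qquad F_1=\sqrt\beta\,(A^0-\tilde A),\qquad F_2=\sqrt\beta\,B^0,$$
and obtain
$$\log\hat\nu(\sqrt bM)\le\beta\kappa\bigl(\tfrac12|A^*|^2-\la A^0,\tilde A\ra\bigr)+o(\Lambda_N).$$
Now $|\la B^0,\tilde A\ra|\le\tau\|B^0\|_1=o(\Lambda_N)$, so that $\la A^0,\tilde A\ra=2\pi\la M,\tilde A\ra+o(\Lambda_N)$.

The identity $D_jM_l=(dM)_{jl}+D_lM_j$ shows that $|\la D_jM,A'\ra|\le\|dM\|_1\|A'\|_\infty$ for all $A'\in\cV$. We apply this to translates of $A^*$ and sum along lattice paths. Since $\|dM\|_1\le|dM|^2$, we get
$$|\la M,\tilde A-A^*\ra|\le C\tau\|dM\|_1\log N=o(\Lambda_N).$$
Together with \eqref{duality} and $\Upsilon=\beta\kappa$, this proves \eqref{single}.

\smallskip
(b) {\em Summation.} Let $\cE_N$ be the minimum of $E_\tau(M)$ over the admissible classes with $\iota_N(dM)\in\mathcal K$, or $+\infty$ if there are none. Since $\mathcal K$ is closed, Proposition \ref{liminf} gives
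$$\liminf\Upsilon\cE_N/\Lambda_N\ge(1-\gamma)\inf_{\mathcal K}I.$$
By \eqref{wind}, at most $C(\log N)^n$ admissible classes have a given differential. Hence \eqref{peierls}, \eqref{entropy} and \eqref{single} yield
$$\PP(T_N\in\mathcal K)\le Ce^{-L\Lambda_N/2}+e^{-\Upsilon\cE_N+o(\Lambda_N)} .$$
We let $N\to\infty$, and then $L\to\infty$ and $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}(iii)} (lower bound)]
Let $T\in\mathcal O$ be an integral boundary. Let $\eta=d\theta+2\pi M_N$ be given by Proposition \ref{recovery}, and set $F=\sqrt\beta\,\eta$ and $Q_N=dM_N$. Let $\mathcal A$ be the event that $m$ is in the class of $M_N+m_s$ for some $s\in\cS$.

\smallskip
(a) {\em The vorticity on $\mathcal A$.} On this event $dm=Q_N+s$. Let $s'$ be the sum of the components of $s$ that are incompatible with some component of $Q_N$. Then $\|s'\|_1\le C\ell\|Q_N\|_1$, and the other components of $s$ are components of $dm$. So the long part of $dm$ is $Q_N+s'-s''$, where $s''$ is the short part of $Q_N+s'$. Therefore
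$$\bF(T_N-\iota_NQ_N)\le N^{1-n}\bigl(\|m_{s'}\|_1+\|m_{s''}\|_1\bigr)\le C\ell^2N^{1-n}\|Q_N\|_1\to0 .$$
Thus $\mathcal A\subset\{T_N\in\mathcal O\}$ for large $N$. Since $PF=\sqrt bPM_N$ and $\varphi$ is symmetric,
\begin{equation}\label{PA}
\PP(\mathcal A)=\frac{Z_\cS}Z\,e^{-\frac12|PF|^2}E_\mu e^{\la PF,\varphi\ra}.
\end{equation}
Moreover $Z_\cS/Z\to1$ by Lemma \ref{apriori}.

\smallskip
(b) {\em The response of the short vortices.} Fix $\gamma\in(0,1/16)$. Let $A$ be equal to $F$ on the edges where $|\eta_e|\le N^{-\gamma/2}$, and to $0$ elsewhere. Set
$$B=PF-KA=K(F-A)+\frac{\sqrt b}{8n}d^*Q_N\in\cV .$$
By Proposition \ref{recovery}, $|F-A|^2+|B|^2\le(C\gamma+o(1))\Lambda_N$. Here and below $C$ does not depend on $\gamma$.

Consider the entire function
$$f(z)=e^{-\frac12z^2\la A,\Gamma A\ra}E_\nu e^{z\la A,X\ra}.$$
We have $f(0)=1$, and Lemma \ref{gauss} gives $\log|f|\le o(\Lambda_N)$ for $|z|\le2$. Slit this disc along the segment
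$$\{it:1-2\sqrt\gamma\le t\le1-\sqrt\gamma\}.$$
The segment has positive harmonic measure from $0$, independent of $N$. Since $\log|f|$ is subharmonic, there is a point $it$ of the segment with $\log|f(it)|\ge-o(\Lambda_N)$. By \eqref{SG} this means that
$$\log E_\mu e^{t\la KA,\varphi\ra}\ge\frac{t^2}2\la A,(K-\Gamma)A\ra-o(\Lambda_N).$$

Since $\hat\nu\le1$ and $K\ge\frac12P$, \eqref{SG} also gives $E_\mu e^{\la B',\varphi\ra}\le e^{|B'|^2}$ for all $B'\in\cV$. By H\"older's inequality,
$$E_\mu e^{t\la KA,\varphi\ra}\le\bigl(E_\mu e^{\la PF,\varphi\ra}\bigr)^t\exp\Bigl(\frac{t^2}{1-t}|B|^2\Bigr).$$
Combining the last two displays, we obtain
\begin{equation}\label{response}
\log E_\mu e^{\la PF,\varphi\ra}\ge\frac12\la F,(K-\Gamma)F\ra-(C\sqrt\gamma+o(1))\Lambda_N .
\end{equation}

\smallskip
(c) {\em Conclusion.} For each $k_0>0$, the part of $PF$ with frequencies $|k|\ge k_0$ has squared norm at most $Ck_0^{-2}|dF|^2=o(\Lambda_N)$. Since $K$ and $\Gamma$ vanish on exact forms, Lemma \ref{homog} gives
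$$\la F,(K-\Gamma)F\ra=(1-\kappa)|PF|^2+o(\Lambda_N).$$
We insert this and \eqref{response} in \eqref{PA}, and use $|PF|^2\le\beta|\eta|^2$. The result is
$$\log\PP(\mathcal A)\ge-\frac\kappa2|PF|^2-(C\sqrt\gamma+o(1))\Lambda_N\ge-\bigl(\pi\Upsilon\bM(T)+C\sqrt\gamma+o(1)\bigr)\Lambda_N .$$
Since $\gamma$ and $T$ are arbitrary, the lower bound follows.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{ring}}]
An integral boundary $T$ in the three-dimensional torus is a countable sum of closed curves whose lengths add up to $\bM(T)$ \cite[4.2.25]{Fe}. If $\bM(T)<1$, each of them lifts to a closed curve in $\mathbb R^3$. A closed curve of length $l$ bounds a current of mass at most $l^2/4\pi$, and only round circles require this much \cite{Al}. Hence $\bF(T)\le\bM(T)^2/4\pi$, with equality for $T\ne0$ only if $T$ is a single round circle.

Conversely, consider a circle of radius $\rho<1/(2\pi)$, centred at $0$ and with unit normal $e$. Define
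$$V(y)=\tfrac12\chi(|y|)\,e\times y,\qquad t^2\chi(t)=\min\{t^2,(2\rho^2-t^2)_+\}.$$
This Lipschitz field is supported in a ball of radius less than $1/2$, and its circulation along the circle is $\pi\rho^2$. Its curl is obtained by multiplying the radial part of $e$ by $\chi$ and the tangential part by $(t^2\chi)'/2t$. Thus $|{\rm curl}\,V|\le1$. Testing with mollifications of $V$ shows that the circle has flat norm exactly $\pi\rho^2$.

It follows that the infimum of $I$ is $2\pi^2\Upsilon r$ on both $\{\bF\ge\pi r^2\}$ and $\{\bF>\pi r^2\}$. On the first set it is attained exactly by the circles of radius $r$. Theorem \ref{main} gives the limit. Since $I$ has compact sublevel sets, its infimum increases strictly when a neighbourhood of those circles is removed. The upper bound then gives the conditional statement.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABO} G. Alberti, S. Baldo and G. Orlandi. Variational convergence for functionals of Ginzburg--Landau type. {\em Indiana Univ. Math. J.} 54 (2005).
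\bibitem{AC} R. Alicandro and M. Cicalese. Variational analysis of the asymptotics of the $XY$ model. {\em Arch. Ration. Mech. Anal.} 192 (2009).
\bibitem{Al} F. Almgren. Optimal isoperimetric inequalities. {\em Indiana Univ. Math. J.} 35 (1986).
\bibitem{Bo} T. Bodineau. The Wulff construction in three and more dimensions. {\em Comm. Math. Phys.} 207 (1999).
\bibitem{Bou} J. Bourgain. On a homogenization problem. {\em J. Stat. Phys.} 172 (2018).
\bibitem{CDO} G. Canevari, F. L. Dipasquale and G. Orlandi. The Yang--Mills--Higgs functional on complex line bundles: $\Gamma$-convergence and the London equation. {\em Arch. Ration. Mech. Anal.} 247 (2023); arXiv:2206.03327.
\bibitem{CP} R. Cerf and \'A. Pisztora. On the Wulff crystal in the Ising model. {\em Ann. Probab.} 28 (2000).
\bibitem{CD} J. G. Conlon and M. Dabkowski. Extensions of the Brascamp--Lieb inequality and the dipole gas. arXiv:2412.05122.
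\bibitem{DW} P. Dario and W. Wu. Massless phases for the Villain model in $d\ge3$. arXiv:2002.02946.
\bibitem{DKS} R. Dobrushin, R. Koteck\'y and S. Shlosman. {\em Wulff Construction: A Global Shape from Local Interaction}. Amer. Math. Soc., 1992.
\bibitem{ER} H. El Bouanani and M. Rouleux. Vortices and magnetization in Kac's model. arXiv:math-ph/0606052.
\bibitem{Fe} H. Federer. {\em Geometric Measure Theory}. Springer, 1969.
\bibitem{FBJ} M. E. Fisher, M. N. Barber and D. Jasnow. Helicity modulus, superfluidity, and scaling in isotropic systems. {\em Phys. Rev. A} 8 (1973).
\bibitem{FS} J. Fr\"ohlich and T. Spencer. Massless phases and symmetry restoration in abelian gauge theories and spin systems. {\em Comm. Math. Phys.} 83 (1982).
\bibitem{HS} M. Hairer and K. Seong. Fluctuations of vortex Gibbs measures. arXiv:2612.24936.
\bibitem{JS} R. L. Jerrard and H. M. Soner. The Jacobian and the Ginzburg--Landau energy. {\em Calc. Var. Partial Differential Equations} 14 (2002).
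\bibitem{KP} R. Koteck\'y and D. Preiss. Cluster expansion for abstract polymer models. {\em Comm. Math. Phys.} 103 (1986).
\bibitem{LF} J. S. Langer and M. E. Fisher. Intrinsic critical velocity of a superfluid. {\em Phys. Rev. Lett.} 19 (1967).
\bibitem{Le} M. Ledoux. Isoperimetry and Gaussian analysis. In {\em Lecture Notes in Math.} 1648, Springer, 1996.
\bibitem{MS} O. A. McBryan and T. Spencer. On the decay of correlations in $SO(n)$-symmetric ferromagnets. {\em Comm. Math. Phys.} 53 (1977).
\bibitem{NS} A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. {\em Comm. Math. Phys.} 183 (1997).
\bibitem{NW} C. M. Newman and W. Wu. Gaussian fluctuations for the classical $XY$ model. arXiv:1605.01297.
\bibitem{So} M. Solci. Nonlocal-interaction vortices. arXiv preprint, 2023.
\bibitem{Ue} D. Ueltschi. Cluster expansions and correlation functions. {\em Mosc. Math. J.} 4 (2004).
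\end{thebibliography}

\end{document}
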